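\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\AG}{AG}

\title[The half-plane property and incidence geometry]{The Half-Plane Property \\ and Incidence Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A matroid has the weak half-plane property if its bases form the support of a stable polynomial. We show that this property forces the sharp incidence inequalities of complex projective geometry, and we use it to prove new theorems about point configurations over $\CC$. Let $M$ be a simple matroid of rank $r\geq 2$ on $n$ elements with the weak half-plane property.
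\begin{enumerate}
\item We prove an inequality for the flats of $M$ of each rank, and we extend to $M$ the Miyaoka--Yau type inequalities of Langer and of de Borbon and Panov. We show that some point of $M$ lies on at least $(1-2/r)n+1$ lines.
\item We prove that if $M$ has no $U_{2,t+3}$-minor, then $n\leq t\binom r2+r$. This is sharp for all $r$ and $t$. Geelen, Nelson and Walsh had proved it for complex-representable matroids of sufficiently large rank. It follows that a $\Delta$-modular matrix of rank $r$ has $O(\Delta r^2)$ distinct columns.
\item We prove that if $k\geq 2$ and $r\geq 5k-6$, then $M$ has a flat of rank $k$ with exactly $k$ points. The case $k=2$ extends Kelly's complex Sylvester--Gallai theorem. For complex-representable matroids, Geelen and Kroeker had obtained the conclusion for $r\geq 4^{k-1}$.
\end{enumerate}
We end with some questions.
\end{abstract}

\maketitle

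\section{Introduction}

A polynomial in $\CC[z_1,\ldots,z_n]$ is \emph{stable} if it has no zero all of whose coordinates have positive imaginary part. Choe, Oxley, Sokal and Wagner \cite{COSW} discovered that the monomials of a homogeneous multi-affine stable polynomial are the bases of a matroid. The matroids that arise in this way are said to have the \emph{weak half-plane property}, and we call them \emph{WHPP matroids}. They include the matroids representable over $\CC$ \cite{COSW} or over the quaternions \cite{AB}, the finite subsets of the octonionic plane \cite{AB}, and the V\'amos matroid \cite{WW}. Br\"and\'en \cite{Br} showed that the Fano matroid is not WHPP, and asked how the class can be described in terms of matroid theory. His argument was extended to all projective geometries over finite fields and all non-regular binary matroids in \cite{BG}. It rests on multiplicative relations among the coefficients, for which there is now a general theory \cite{BHKL}.

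What does the support of a stable polynomial look like as a configuration of points and lines? Configurations over $\CC$ obey restrictions that fail in positive characteristic. Hirzebruch \cite{Hi} derived one from the Bogomolov--Miyaoka--Yau inequality. Kelly \cite{Ke} used it to show that a finite set spanning complex projective $3$-space has a two-point line. Langer \cite{La} sharpened Hirzebruch's inequality, and de Borbon and Panov \cite{dBP1} extended it to all dimensions. We show that these restrictions follow from the half-plane property alone, with no coordinates. The argument is flexible enough to give results that are, to our knowledge, new over $\CC$ as well.

In Section~\ref{flats} we prove the basic inequalities. In Section~\ref{lines} we prove that a simple WHPP matroid of rank $r\geq 2$ on $n$ points has a point on at least
$$
\Big(1-\frac 2r\Big)n+1
$$
lines. In Section~\ref{size} we deduce that a simple WHPP matroid of rank $r$ with no $U_{2,t+3}$-minor has at most
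$$
t\binom r2+r
$$
elements, which is best possible for all $r$ and $t$. For WHPP matroids, \cite{BG} and the growth rate theorem \cite{GKW} give a quadratic bound with an unspecified constant. The sharp bound for complex-representable matroids is the main theorem of the memoir \cite{GNW}, where the rank has to be sufficiently large in terms of $t$. We need no hypothesis on the rank, and this gives a bound for $\Delta$-modular matrices that is linear in $\Delta$ and quadratic in $r$. In Section~\ref{sg} we prove that rank $5k-6$ forces a flat of rank $k$ with exactly $k$ points. This replaces the exponential bound $4^{k-1}$ of Geelen and Kroeker \cite{GK} for complex-representable matroids by a linear one, which is the right order of growth.

The method has a linear-algebraic ancestor. One rescales a vector configuration until it is evenly spread, and then observes that dependent vectors cannot be nearly orthogonal. This idea underlies the rank bounds of \cite{BDWY,DSW,DGOS}, and it was used in \cite{dBP2} to reprove the inequality of \cite{dBP1}. We replace the vectors by a random basis whose law is strongly Rayleigh in the sense of \cite{BBL}, the squared inner products by covariances, and the rescaling by that of Gurvits \cite{Gu}. For complex-representable matroids, Theorem~\ref{density} can also be deduced from \cite{dBP1}, although we have not seen this done.

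\section{Matroids, Base Polytopes and Random Bases}

We follow \cite{Ox} for matroid terminology. Let $M$ be a matroid of rank $r$ on $E=\{1,\ldots,n\}$, with rank function $\rk$. A \emph{line} is a flat of rank two. If $M$ is simple we call its elements \emph{points}, and we write $\ell_e$ for the number of lines through the point $e$. For $x\in\RR^E$ and $A\subseteq E$ put $x(A)=\sum_{e\in A}x_e$. The \emph{base polytope} $P(M)$ is the convex hull of the indicator vectors $1_B$ of the bases. By Edmonds' theorem it consists of the vectors $x\geq 0$ such that $x(E)=r$ and $x(F)\leq\rk(F)$ for every flat $F$. Sums written $\sum_{i\neq j}$ run over ordered pairs.

We need three facts about stable polynomials. They are \cite[Theorem 6.1]{COSW}, the closure properties in \cite[Sections 2 and 3]{COSW}, and one direction of \cite[Theorem 5.6]{Br}.

\begin{proposition}\label{known}\leavevmode
\begin{itemize}
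\item[(a)] The non-zero coefficients of a homogeneous stable polynomial are positive multiples of one another.
\item[(b)] Each of the following operations produces from stable polynomials either a stable polynomial or zero: multiplying a variable by a positive number, identifying variables, setting a variable equal to a real number, differentiating, and taking a coefficientwise limit in bounded degree.
\item[(c)] If $f$ is real, multi-affine and stable, then $\partial_if\cdot\partial_jf\geq f\cdot\partial_i\partial_jf$ on $\RR^n$ for all $i,j$.
\end{itemize}
\end{proposition}

By (b), minors of WHPP matroids are WHPP. Call a random basis $B$ of $M$ \emph{stable} if the polynomial
$$
g(z)=\mathbb{E}\prod_{e\in B}z_e
$$
is stable. Some bases may have probability zero. The \emph{marginals} of $B$ are the numbers $x_e=\Pr(e\in B)$. The next lemma is the usual maximum entropy construction.

\begin{lemma}\label{scale}
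If $M$ is WHPP and $x\in P(M)$, then $M$ has a stable random basis with marginals $x$.
\end{lemma}

\begin{proof}
By Proposition~\ref{known}(a) there is a stable polynomial $f=\sum_Ba(B)\prod_{e\in B}z_e$, summed over the bases, with all $a(B)>0$. Suppose first that $x$ is in the relative interior of $P(M)$. Let $U$ be the linear span of the vectors $1_B-x$, and put
$$
\Phi(u)=\sum_Ba(B)\exp\langle u,1_B-x\rangle,\qquad u\in U.
$$
For each non-zero $u\in U$ some $\langle u,1_B-x\rangle$ is positive. Hence $\Phi$ tends to infinity at infinity, and it has a minimum at some $u$. Give each basis a probability proportional to its term in $\Phi(u)$. The gradient of $\Phi$ vanishes at $u$, so $\mathbb{E}(1_B-x)=0$. The polynomial $g$ is a positive multiple of $f(e^{u_1}z_1,\ldots,e^{u_n}z_n)$, so it is stable.

For general $x$, approximate $x$ from the relative interior and take a convergent subsequence of the corresponding laws. The limiting polynomial has the value $1$ at $(1,\ldots,1)$, so it is stable by Proposition~\ref{known}(b).
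\end{proof}

For a stable random basis $B$ with marginals $x$, and for $i\neq j$, write
$$
c_{ij}=x_ix_j-\Pr(i,j\in B).
$$

\begin{lemma}\label{prob}
Let $B$ be a stable random basis with marginals $x$.
\begin{itemize}
\item[(a)] We have $c_{ij}\geq0$, and $\sum_{j:\,j\neq i}c_{ij}=x_i(1-x_i)$ for each $i$.
\item[(b)] If $k\geq1$ and $\rk(A)\leq k$, then $\Pr(|B\cap A|=k)\leq (x(A)/k)^k$.
\item[(c)] If $\rk(A)\leq2$, then
$$
\sum_{i\neq j\in A}c_{ij}\geq\frac12x(A)^2-\sum_{i\in A}x_i^2.
$$
\end{itemize}
\end{lemma}

\begin{proof}
The inequality in (a) is Proposition~\ref{known}(c) for $g$ at $(1,\ldots,1)$. Since $|B|=r$, the sum in (a) equals $x_i(r-x_i)-(r-1)x_i=x_i(1-x_i)$.

For (b), set $z_e=s$ for $e\in A$ and $z_e=1$ otherwise. Then $g$ becomes $\phi(s)=\mathbb{E}\,s^{|B\cap A|}$, which has only real zeros by Proposition~\ref{known}(b). It has non-negative coefficients, degree at most $k$, and $\phi(1)=1$. Therefore
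$$
\phi(s)=\prod_{i=1}^k(1-\theta_i+\theta_is),\qquad 0\leq\theta_i\leq1.
$$
Now $\sum_i\theta_i=\phi'(1)=x(A)$ and $\prod_i\theta_i=\Pr(|B\cap A|=k)$, so (b) is the inequality of the arithmetic and geometric means.

The left-hand side in (c) equals $x(A)^2-\sum_{i\in A}x_i^2-2\Pr(|B\cap A|=2)$, so (c) follows from (b).
\end{proof}

\section{Inequalities for the Flats of a Support}\label{flats}

\begin{theorem}\label{allflats}
Let $M$ be a WHPP matroid of rank $r$, let $x\in P(M)$, and let $1\leq k\leq r$. Then
$$
\sum_Fx(F)^k\geq k^k\binom rk,
$$
where the sum is over the flats of rank $k$.
\end{theorem}

\begin{proof}
Let $B$ be a stable random basis with marginals $x$. The $k$-subsets of $B$ span distinct flats, and these are exactly the flats $F$ of rank $k$ with $|B\cap F|=k$. Thus $\sum_F\Pr(|B\cap F|=k)=\binom rk$. Apply Lemma~\ref{prob}(b) to each term.
\end{proof}

When $k=2$, negative correlation lets us discard any lines we choose.

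\begin{theorem}\label{my}
Let $M$ be a simple WHPP matroid, let $x\in P(M)$, and let $\LL$ be any set of lines of $M$. Then
$$
\sum_{L\in\LL}\Big(\frac12x(L)^2-\sum_{i\in L}x_i^2\Big)\leq\sum_{i\in E}x_i(1-x_i).
$$
\end{theorem}

\begin{proof}
Two distinct points lie on exactly one line. By Lemma~\ref{prob}(c) and (a), the left-hand side is at most $\sum_{i\neq j}c_{ij}$, which equals the right-hand side.
\end{proof}

If $M$ is representable over $\CC$ and $\LL$ consists of the lines with at least three points, this is the Miyaoka--Yau inequality of \cite{dBP1}.

\begin{corollary}\label{langer}
Let $M$ be a simple WHPP matroid of rank $r\geq2$ on $n$ points, such that $|F|\leq n\rk(F)/r$ for every flat $F$. Then
$$
\sum_L|L|\geq\Big(1-\frac2r\Big)n^2+n,
$$
where the sum is over all lines.
\end{corollary}

\begin{proof}
The constant vector $r/n$ lies in $P(M)$, so Theorem~\ref{my} gives $\sum_L|L|(|L|-2)\leq2n(n/r-1)$. Subtract this from the identity $\sum_L|L|(|L|-1)=n(n-1)$.
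\end{proof}

For $r=3$ the hypothesis says that no line has more than $2n/3$ points. The conclusion is then $\sum_L|L|\geq n(n+3)/3$, which is Langer's inequality \cite{La}. In particular, that inequality holds in the quaternionic and octonionic planes.

\begin{example}\label{fano}
The Fano matroid has $\sum_L|L|=21<70/3$, so we recover the theorem of \cite{Br} that it is not WHPP. The affine plane $\AG(2,3)$, realized over $\CC$ by the nine flexes of a smooth cubic, has $\sum_L|L|=36$ and gives equality.
\end{example}

\section{The Lines through a Point}\label{lines}

In general the constant vector does not lie in the base polytope. As a substitute we use the point of the polytope nearest to the origin, which we call the \emph{balanced point}. It is the lexicographically optimal base of Fujishige \cite{Fu}. We include proofs of the properties we need.

\begin{lemma}\label{balanced}
Let $x$ be the balanced point of a loopless matroid $N$. Then all coordinates of $x$ are positive, and for each real $\lambda$ the set $Z=\{e:x_e\leq\lambda\}$ is a flat with $x(Z)=\rk(Z)$.
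\end{lemma}

\begin{proof}
We have $\langle x,y\rangle\geq\langle x,x\rangle$ for all $y\in P(N)$. So $x$ is a convex combination of vectors $1_B$ for bases $B$ that minimize $x(B)$. For such a basis, $B\cap Z$ spans $Z$. Indeed, if $e\in Z$ were not spanned by $B\cap Z$, its fundamental circuit would contain an element $j\in B\setminus Z$, and exchanging $j$ for $e$ would decrease $x(B)$. Hence $x(Z)=\rk(Z)$.

Taking $\lambda=0$ shows that the elements with $x_e=0$ are loops, so there are none. Finally, the closure $\overline Z$ of $Z$ satisfies $x(\overline Z)\leq\rk(Z)=x(Z)$, so $\overline Z=Z$.
\end{proof}

Unequal weights on a line force some pairs of its elements to exclude each other.

\begin{lemma}\label{oneline}
Let $N$ be a loopless WHPP matroid with balanced point $x$, and let $B$ be a stable random basis with marginals $x$. Let $L$ be a line, and put
$$
w=\max_{e\in L}x_e,\qquad H=\{e\in L:x_e=w\}.
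$$
\begin{itemize}
\item[(a)] If $A\subseteq H$ has $a$ elements, then $\sum_{i\neq j\in A}c_{ij}\geq\frac12w^2a(a-2)$.
\item[(b)] If $H\neq L$, then $L\setminus H$ is a parallel class, and $c_{ij}=w^2$ for all distinct $i,j\in H$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is a case of Lemma~\ref{prob}(c). For (b), let $Z=\{e:x_e<w\}$. By Lemma~\ref{balanced} this is a flat with $x(Z)=\rk(Z)$, so $|B\cap Z|=\rk(Z)$ almost surely. The flat $L\setminus H=L\cap Z$ is non-empty and properly contained in $L$, so it is a parallel class. Together with any $i\in H$ it spans $L$. Hence $\rk(Z\cup\{i,j\})=\rk(Z)+1$ for distinct $i,j\in H$, and therefore $\Pr(i,j\in B)=0$.
\end{proof}

\begin{theorem}\label{dirac}
Every simple WHPP matroid of rank $r\geq2$ on $n$ points has a point $e$ with
$$
\ell_e\geq\Big(1-\frac2r\Big)n+1.
$$
\end{theorem}

\begin{proof}
Let $x$ be the balanced point, and take a stable random basis with marginals $x$. Let $w$ be the largest coordinate of $x$, so that $w\geq r/n$, and let $T=\{e:x_e=w\}$. We claim that if $L$ is a line meeting $T$ and $H=L\cap T$, then
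\begin{equation}\label{toplayer}
\sum_{i\neq j\in H}c_{ij}\geq\frac12w^2|H|(|L|-2).
\end{equation}
If $H=L$ this is Lemma~\ref{oneline}(a). Otherwise, since the matroid is simple, Lemma~\ref{oneline}(b) gives $|L|=|H|+1$, and the left-hand side equals $w^2|H|(|L|-2)$.

Sum \eqref{toplayer} over the lines meeting $T$. By Lemma~\ref{prob}(a),
$$
\frac12w^2\sum_{e\in T}\sum_{L\ni e}(|L|-2)\leq|T|\,w(1-w).
$$
So some $e\in T$ satisfies
$$
n-1-\ell_e=\sum_{L\ni e}(|L|-2)\leq\frac2w-2\leq\frac{2n}r-2,
$$
as required.
\end{proof}

For $r=3$ and real or complex points, this is the bound in the weak Dirac problem that was derived from Langer's inequality in \cite{Ha,dZ}.

\begin{corollary}\label{kelly}
A simple WHPP matroid of rank at least $3$ has a line with at most three points. A simple WHPP matroid of rank at least $4$ has a line with exactly two points.
\end{corollary}

\begin{proof}
If every line has at least $m$ points, then $\ell_e\leq(n-1)/(m-1)$ for all $e$. This contradicts Theorem~\ref{dirac} when $m=4$ and $r\geq3$, and also when $m=3$ and $r\geq4$.
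\end{proof}

Together with Example~\ref{fano}, this shows that no finite projective plane is WHPP, whether or not it is Desarguesian.

\section{The Size of a Support}\label{size}

Recall that $U_{2,m}$ is the simple matroid of rank two on $m$ points.

\begin{theorem}\label{density}
Let $t\geq1$ be an integer, and let $M$ be a simple WHPP matroid of rank $r$ with no $U_{2,t+3}$-minor. Then $M$ has at most $t\binom r2+r$ elements.
\end{theorem}

\begin{proof}
We use induction on $r$, the statement being clear for $r\leq2$. Let $r\geq3$, let $n$ be the number of elements, and choose $e$ as in Theorem~\ref{dirac}. The simplification of $M/e$ is a WHPP matroid of rank $r-1$ with $\ell_e$ elements and no $U_{2,t+3}$-minor. Hence
$$
\frac{r-2}r\,n\leq\ell_e-1\leq t\binom{r-1}2+r-2=\frac{r-2}r\Big(t\binom r2+r\Big).
$$
Cancelling $(r-2)/r$ gives the bound.
\end{proof}

\begin{example}\label{dowling}
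Let $u_1,\ldots,u_r$ be a basis of $\CC^r$. The vectors $u_i$, together with the vectors $u_i-\zeta u_j$ for $i<j$ and $\zeta^t=1$, represent the \emph{Dowling geometry} of the cyclic group of order $t$, see \cite{Do}. It has $t\binom r2+r$ points. Contracting a point and simplifying gives the Dowling geometry of rank $r-1$ for the same group, so there is no $U_{2,t+3}$-minor. Thus Theorems~\ref{dirac} and~\ref{density} are sharp in every rank.
\end{example}

\begin{corollary}\label{twofields}
A simple WHPP matroid of rank $r$ that is representable over $\GF(q)$ has at most $(q-1)\binom r2+r$ elements. In particular this holds for simple matroids representable over both $\GF(q)$ and $\CC$, and the bound is attained among them for all $q$ and $r$.
\end{corollary}

\begin{proof}
The matroid $U_{2,q+2}$ is not representable over $\GF(q)$, so Theorem~\ref{density} applies with $t=q-1$. For this $t$, the matroid of Example~\ref{dowling} is represented over $\GF(q)$ by letting $\zeta$ run through the non-zero elements of the field.
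\end{proof}

For regular matroids ($q=2$) this is Heller's theorem \cite{He}, and for $q=3$ the bound $r^2$ goes back to Kung \cite{Ku}.

An integer matrix with $r$ rows and rank $r$ is \emph{$\Delta$-modular} if its $r\times r$ minors are at most $\Delta$ in absolute value. The number of distinct columns of such a matrix is known to be $O(\Delta^2r^2)$ by \cite{LPSX}, and $O(\Delta r^4)$ by \cite{AS}. The next corollary improves both estimates.

\begin{corollary}
Let $A$ be a $\Delta$-modular matrix of rank $r$ whose columns are non-zero and pairwise distinct up to sign. Then $A$ has at most $\Delta(r^2+4)$ columns.
\end{corollary}

\begin{proof}
First let $X$ be a non-empty set of non-zero, pairwise non-parallel columns of a $\delta$-modular matrix, where $\delta\geq1$ is real, and let $\rho$ be the rank of $X$. Choose a prime $p$ with $\lfloor\delta\rfloor<p\leq2\lfloor\delta\rfloor$. A maximal minor vanishes modulo $p$ only if it is zero, so the matrix represents the same matroid over $\QQ$ and over $\GF(p)$. By Corollary~\ref{twofields},
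\begin{equation}\label{primitive}
|X|\leq(2\delta-1)\binom\rho2+\rho\leq\delta\rho^2.
\end{equation}

Now choose a primitive integer vector $v$ in the direction of each parallel class of columns of $A$. Let $\mu(v)$ be the largest integer such that one of $\pm\mu(v)v$ is a column, and put $V_s=\{v:\mu(v)\geq s\}$. The number of columns is at most $\sum_v\mu(v)=\sum_{s\geq1}|V_s|$.

Suppose $V_s$ is non-empty and has rank $\rho$. Add $r-\rho$ columns of $A$ to $V_s$ to form a matrix of rank $r$. A non-zero maximal minor of this matrix uses exactly $\rho$ vectors from $V_s$. Multiplying each of them by its $\mu(v)$ produces a minor of $A$, up to sign. So the new matrix is $(\Delta/s^\rho)$-modular. It follows that $s^\rho\leq\Delta$, and by \eqref{primitive} that $|V_s|\leq\Delta\rho^2/s^\rho$.

The term $s=1$ is at most $\Delta r^2$. The terms with $s\geq2$ and $\rho=1$ equal $1$ and have $s\leq\Delta$, so they contribute at most $\Delta$. For $s,\rho\geq2$ we have $\rho^2/s^\rho\leq\rho^22^{2-\rho}/s^2\leq9/(2s^2)$. Since $\sum_{s\geq2}s^{-2}<2/3$, the remaining terms contribute less than $3\Delta$.
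\end{proof}

\section{A Sylvester--Gallai Theorem for Flats}\label{sg}

A flat of rank $k$ has exactly $k$ elements precisely when it is independent. We build such a flat one element at a time. For a loopless matroid $N$ with balanced point $x$, let $S(N)$ be the set of elements that are parallel to no other element, and put
$$
m(N)=x(S(N)).
$$
If $I$ is an independent flat of $M$, then $M/I$ is loopless, and $I\cup\{e\}$ is again an independent flat for every $e\in S(M/I)$. We will show that $e$ can be chosen so that $m$ drops by less than $5$. The balanced point has to be recomputed after each contraction, and the first lemma controls this change.

\begin{lemma}\label{monotone}
Let $N$ be loopless and let $e\in S(N)$. Let $x$ and $x'$ be the balanced points of $N$ and $N/e$. Then $x'_j\leq x_j$ for all $j\neq e$.
\end{lemma}

\begin{proof}
Suppose $x_j<x'_j$ for some $j$. Put $\lambda=x_j$ and
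$$
Z=\{i:x_i\leq\lambda\},\qquad Y=\{e\}\cup\{i\neq e:x'_i\leq\lambda\}.
$$
Let $\rk$ be the rank function of $N$. Lemma~\ref{balanced} gives $x(Z)=\rk(Z)$ and $x'(Y\setminus\{e\})=\rk(Y)-1$. Using these equalities and submodularity,
$$
x'(Z\setminus Y)\leq\rk(Y\cup Z)-\rk(Y)\leq\rk(Z)-\rk(Y\cap Z)\leq x(Z\setminus Y).
$$
But $Z\setminus Y$ contains $j$, and $x'_i>\lambda\geq x_i$ for each of its elements $i$. This is a contradiction.
\end{proof}

Call a line \emph{long} if it has at least three elements, counting parallel elements separately. For $e\in S(N)$, let $D_e$ be the set of $j\in S(N)\setminus\{e\}$ such that the line spanned by $e$ and $j$ is long.

\begin{lemma}\label{degree}
Let $N$ be a loopless WHPP matroid with balanced point $x$, and suppose that $S=S(N)$ is non-empty. Then $x(D_e)\leq4(1-x_e)$ for some $e\in S$.
\end{lemma}

\begin{proof}
Take a stable random basis with marginals $x$. We claim that if $L$ is a long line and $A=L\cap S$, then
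\begin{equation}\label{longline}
\sum_{i\neq j\in A}x_ix_j\leq4\sum_{i\in A}\ \sum_{j\in L\setminus\{i\}}c_{ij}.
\end{equation}
We may assume that $a=|A|\geq2$. Let $w$ and $H$ be as in Lemma~\ref{oneline}. The left-hand side of \eqref{longline} is at most $w^2a(a-1)$. There are four cases.

\emph{Case 1: $H=L$ and $a\geq3$.} By Lemma~\ref{oneline}(a), the right-hand side is at least $2w^2a(a-2)$, which is at least $w^2a(a-1)$.

\emph{Case 2: $H=L$ and $a=2$.} Add a third element of $L$ to $A$. By Lemma~\ref{oneline}(a), the sum of $c_{ij}$ over the three unordered pairs in this triple is at least $3w^2/4$. Each pair meets $A$, so the right-hand side is at least $3w^2$. The left-hand side is $2w^2$.

\emph{Case 3: $H\neq L$ and $A\subseteq H$.} By Lemma~\ref{oneline}(b), $c_{ij}=x_ix_j$ for all distinct $i,j\in A$, and \eqref{longline} follows.

\emph{Case 4: $A\not\subseteq H$.} The parallel class $L\setminus H$ meets $S$, so it is a single element. Hence $|A\cap H|=a-1$, and $|H|\geq2$ because $L$ is long. By Lemma~\ref{oneline}(b), the right-hand side is at least
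$$
4w^2(a-1)(|H|-1)\geq4w^2(a-1)\max(a-2,1)\geq w^2a(a-1).
$$

This proves the claim. If $i\in S$ and $j\neq i$, then $i$ and $j$ lie on exactly one line. Summing \eqref{longline} over the long lines and using Lemma~\ref{prob}(a), we get
$$
\sum_{e\in S}x_e\,x(D_e)\leq4\sum_{e\in S}x_e(1-x_e).
$$
All $x_e$ are positive, so the lemma follows.
\end{proof}

\begin{lemma}\label{step}
Let $N$ be a loopless WHPP matroid with $m(N)\geq4$. Then there is $e\in S(N)$ such that $S(N/e)$ is non-empty and $m(N/e)>m(N)-5$.
\end{lemma}

\begin{proof}
Choose $e$ as in Lemma~\ref{degree}, and let $S'=S(N)\setminus(D_e\cup\{e\})$. If $j\in S'$ then $\{e,j\}$ is a flat of $N$, so $S'\subseteq S(N/e)$. Since $x_e>0$,
$$
x(S')\geq m(N)-x_e-4(1-x_e)>m(N)-4\geq0.
$$
In particular $S'$ is non-empty.

Let $x'$ be the balanced point of $N/e$. The differences $x_j-x'_j$ for $j\neq e$ are non-negative by Lemma~\ref{monotone}, and their sum is $1-x_e$. Therefore
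$$
m(N/e)\geq x'(S')\geq x(S')-1>m(N)-5,
$$
as claimed.
\end{proof}

\begin{theorem}\label{elementary}
Let $k\geq2$. Every simple WHPP matroid of rank at least $5k-6$ has a flat of rank $k$ with exactly $k$ points.
\end{theorem}

\begin{proof}
Let $M$ be such a matroid, of rank $r$. The empty set $I_0$ is an independent flat, and $m(M)=r$. Suppose that $0\leq s\leq k-2$, and that $I_s$ is an independent flat of size $s$ with $m(M/I_s)\geq r-5s$. Then $m(M/I_s)\geq4$. So Lemma~\ref{step} extends $I_s$ to an independent flat $I_{s+1}$ of size $s+1$, such that $m(M/I_{s+1})\geq r-5(s+1)$ and $S(M/I_{s+1})$ is non-empty.

After $k-1$ steps we reach $I_{k-1}$. Adding any element of $S(M/I_{k-1})$ gives an independent flat of size $k$.
\end{proof}

\begin{example}\label{hesse}
The direct sum of $k-1$ copies of $\AG(2,3)$ is representable over $\CC$ and has rank $3k-3$. An independent flat contains at most one point from each copy. Hence the hypothesis in Theorem~\ref{elementary} cannot be weakened below $3k-2$, even over $\CC$.
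\end{example}

\section{Open Problems}

Our inequalities are necessary conditions for the weak half-plane property, and they do not by themselves give the characterization asked for in \cite{Br}. Theorem~\ref{elementary} is sharp for $k=2$, but we do not expect the constant $5$ to be optimal. Example~\ref{hesse} suggests the following question. See \cite{GK} for the complex case.

\begin{question}
Does every simple WHPP matroid of rank at least $3k-2$ have a flat of rank $k$ with exactly $k$ points?
\end{question}

Equality in Theorem~\ref{density} holds for the Dowling geometry of every multiplicative group of $t$ quaternions. There are other extremal examples in low rank, such as $\AG(2,3)$ for $r=3$ and $t=2$.

\begin{question}
Is there a constant $r_0$, independent of $t$, such that for $r\geq r_0$ the only matroids attaining the bound in Theorem~\ref{density} are the Dowling geometries of finite groups of quaternions?
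\end{question}

Finally, the proof of Theorem~\ref{allflats} treats a disconnected flat as if it were connected, and so loses information when $k\geq3$.

\begin{question}
For $k\geq3$, is there a refinement of Theorem~\ref{allflats} that is an equality for the Dowling geometries of Example~\ref{dowling}?
\end{question}

\end{document}
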